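\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dbar}{\overline{\mathbb{D}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sm}{\setminus}
\newcommand{\vep}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1: #2}\par\nopagebreak\smallskip}

\begin{document}
\title{A polynomial hull of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact set $X$ in $\C^2$ whose polynomial hull is strictly larger than $X$ and has topological dimension one. Thus a uniform algebra with proper Shilov boundary can have a one-dimensional maximal ideal space, and a domain of holomorphy in $\D\times\C$ can have a one-dimensional complement. The hull is built from branched coverings of the disc with nonamenable monodromy. We also construct a uniform algebra that has proper Shilov boundary and dense exponentials, answering a question of Dales and Feinstein.
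\end{abstract}

\maketitle

\section{Introduction}

Off the Shilov boundary, the functions in a uniform algebra obey a local maximum principle \cite{Rossi}. It was once hoped that analytic discs in the maximal ideal space always account for this. Stolzenberg \cite{Stol} showed in 1963 that they do not. A much weaker hope survives his example: that the part of the maximal ideal space off the Shilov boundary has at least the \emph{dimension} of a disc. The main purpose of this paper is to show that this too is false, even for polynomial hulls in $\C^2$.

Our starting point is the paper \cite{Izzo} of Izzo. It contains a nontrivial uniform algebra whose maximal ideal space has topological dimension one and in which the exponentials are dense. The Shilov boundary of that algebra is the whole maximal ideal space, so the local maximum principle imposes nothing on it. One is led to ask whether either property is compatible with a proper Shilov boundary. (Terminology is explained in Section~\ref{notation}.)

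\begin{question}\label{Qdim}
If the Shilov boundary of a uniform algebra is a proper subset of its maximal ideal space, must the maximal ideal space have topological dimension at least two? Must this be so for a nontrivial polynomial hull?
\end{question}

\begin{question}[Dales and Feinstein \cite{DF}]\label{Qexp}
Can a uniform algebra with proper Shilov boundary have dense exponentials?
\end{question}

Question~\ref{Qexp} is recalled in the introduction of \cite{Izzo}. We know of no earlier answer to either question. We prove the following.

\begin{theorem}\label{main1}
There is a uniform algebra with proper Shilov boundary whose maximal ideal space has topological dimension one.
\end{theorem}

\begin{theorem}\label{main2}
There is a uniform algebra with proper Shilov boundary in which the exponentials are dense.
\end{theorem}

Both algebras are finitely generated. Theorem~\ref{main1} follows by applying the next result to $P(X)$.

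\begin{theorem}\label{hull}
There is a compact set $X\subset\partial\D\times\C$ with the following properties.
\begin{enumerate}
\item[(i)] The first coordinate function maps $\widehat X$ onto $\Dbar$, with totally disconnected fibers, and $\widehat X\sm X=\widehat X\cap(\D\times\C)$.
\item[(ii)] Both $\widehat X$ and $\widehat X\sm X$ have topological dimension one.
\item[(iii)] The set $(\D\times\C)\sm\widehat X$ is a domain of holomorphy.
\end{enumerate}
\end{theorem}

The theorem is sharp in two respects. A nonempty set of the form $\widehat X\sm X$ is never zero-dimensional, by the local maximum principle, and in $\C^1$ such a set is open. By (iii), the singular set of a holomorphic function of two variables can have topological dimension one.

Theorem~\ref{main2} is contained in the following statement.

\begin{theorem}\label{exp}
There is a compact set $X\subset\C^3$ such that $\widehat X\neq X$ and the exponentials are dense in $P(X)$.
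\end{theorem}

We recall some earlier work. When size is measured metrically, a hull does resemble a surface: a nonempty set $\widehat X\sm X$ has positive two-dimensional Hausdorff measure (see \cite{Stout}). Theorem~\ref{hull} shows that this fact has no topological counterpart. The example closest to ours is Wermer's \cite{Wermer}, a compact set in $\partial\D\times\C$ whose hull projects onto $\Dbar$ and contains no analytic disc. Levenberg \cite{Lev} made that hull pluripolar, and Harz, Shcherbina, and Tomassini \cite{HST} studied the related sets $w=\sum\vep_j\sqrt{z-a_j}$. All these sets are limits of finite branched coverings. As we show in Section~\ref{last}, a hull that is such a limit over a disc has dimension at least two. An example for Theorem~\ref{hull} therefore cannot be obtained by approximation with complex curves.

Dales and Feinstein \cite{DF} constructed a uniform algebra with proper Shilov boundary in which the \emph{invertible} elements are dense. Theorem~\ref{exp} strengthens their result. By the Arens--Royden theorem, the hull in Theorem~\ref{exp} has vanishing first \v Cech cohomology with integer coefficients.

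We now describe the proofs. Like the sets of Wermer type, the hull in Theorem~\ref{hull} is the graph of an infinite sum of multivalued holomorphic functions whose branch points are dense in the disc. The difference is that each summand has a Cantor set of values, namely one for each end of the trivalent tree, and its monodromy group is $\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$. The space of ends is the union of three disjoint pieces, each of which is carried by the monodromy onto the union of the other two. If one tries to count the sheets, the total $d$ must satisfy $3d=2d$. This vanishing of the degree lets us push the projection of the hull off any point of the disc, and a map with totally disconnected fibers that can be pushed off every point has a one-dimensional domain.

The analytic difficulty is to keep the polynomial hull from being larger than the set we construct. For this the values of each summand must cluster at a doubly exponential rate. We achieve that rate by placing the branch points in extremely close pairs and forming Poincar\'e series from rapidly decreasing functions supplied by the Ohsawa--Takegoshi theorem.

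Two ingredients have antecedents outside the subject. The vanishing of the degree is an instance of the ``Ponzi scheme'' phenomenon for nonamenable spaces found by Block and Weinberger \cite{BW}. Open maps that raise dimension, of which the projection in Theorem~\ref{hull} is one, go back to Kolmogorov \cite{Kol}.

The proof of Theorem~\ref{exp} is short and independent of the rest. It combines Izzo's device of adjoining truncated logarithms \cite{Izzo} with the idea, used in \cite{DF}, of keeping a point in a hull by applying the maximum principle on the varieties through it.

We have not obtained the two properties in a single algebra.

\begin{question}
Is there a uniform algebra with proper Shilov boundary that has both dense exponentials and a one-dimensional maximal ideal space?
\end{question}

Nor do our methods decide the question, also recalled in \cite{Izzo}, of whether the Shilov boundary of a maximal uniform algebra can be its whole maximal ideal space.

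Section~\ref{notation} fixes terminology, and Section~\ref{lemmas} contains the lemmas. Theorem~\ref{hull} is proved in Section~\ref{hullproof} and Theorem~\ref{exp} in Section~\ref{expproof}. Section~\ref{last} shows that one-dimensional sets cannot be approximated by complex curves.

\section{Terminology and Notation}\label{notation}

A \emph{uniform algebra} on a compact Hausdorff space $X$ is a closed, point-separating subalgebra of $C(X)$ containing the constants. Its Shilov boundary is \emph{proper} if it is not the whole maximal ideal space. The \emph{exponentials} in a uniform algebra $A$ are the functions $e^a$ with $a\in A$.

For a compact set $X$ in $\C^N$, or in a countable product of copies of $\C$, we write $P(X)$ for the closure of the polynomials in $C(X)$. For $X\subset\C^N$, the \emph{polynomial hull} $\widehat X$ consists of the points at which every polynomial is bounded in modulus by its maximum on $X$. It is the maximal ideal space of $P(X)$. The set $X$ is \emph{polynomially convex} if $\widehat X=X$.

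Dimension means covering dimension. A compact metric space has dimension at most one if and only if, for every $\vep>0$, it has a finite cover by open sets of diameter less than $\vep$ in which no point belongs to three members.

The open unit disc is $\D$, and the coordinates in $\C^2$ are $(z,w)$. For $Y\subset\C^2$ and $E\subset\C$ we put
\[
Y_z=\{w:(z,w)\in Y\},\qquad Y|E=Y\cap(E\times\C).
\]
We call $Y_z$ the \emph{fiber} of $Y$ over $z$. The \emph{fiberwise sum} $Y\oplus Z$ of two subsets of $\Dbar\times\C$ is the set whose fiber over $z$ is $\{w+w':w\in Y_z,\ w'\in Z_z\}$.

The next two definitions are special to this paper.

\begin{definition}
Let $\gamma\geq0$. A compact set $Y\subset\Dbar\times\C$ is \emph{$\gamma$-sparse} if there is a finite set $S\subset\D$, called its \emph{exceptional set}, such that the following hold.
\begin{enumerate}
\item[(S1)] The fibers $Y_z$, $z\in\Dbar$, are nonempty and depend continuously on $z$ in the Hausdorff metric.
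\item[(S2)] There is a constant $c$ such that, for every $T\geq1$, each fiber can be covered by at most $cT^\gamma$ closed discs of radius $e^{-T}$.
\item[(S3)] For every compact convex set $\Omega\subset\Dbar\sm S$ there are a constant $c_\Omega$ and a family $\HH$ of functions holomorphic near $\Omega$ such that
\[
Y_z=\{h(z):h\in\HH\}\qquad(z\in\Omega).
\]
Moreover, for every $T\geq1$ there are $h_1,\dots,h_N\in\HH$, with $N\leq c_\Omega T^\gamma$, such that each member of $\HH$ is within $e^{-T}$ of some $h_l$ uniformly on $\Omega$.
\end{enumerate}
\end{definition}

By (S2), the fibers of a sparse set have length zero. They are therefore totally disconnected and polynomially convex.

\begin{definition}
Let $B\subset\D$ be an open disc. A compact set $Y\subset\Dbar\times\C$ is \emph{inessential over $B$} if there are a point $a\in B$, a compact set $L\subset B$, and a continuous zero-free function $F$ on $Y$ such that $F(z,w)=z-a$ whenever $z\notin L$.
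\end{definition}

Inessentiality over $B$ passes to compact subsets of $Y$ and to discs containing $B$.

\section{Lemmas}\label{lemmas}

We begin with three known results. The first is the local maximum principle.

\begin{lemma}[\cite{Rossi}; see also \cite{Stout}]\label{rossi}
Let $X\subset\C^N$ be compact, and let $U$ be a nonempty relatively open subset of $\widehat X$ disjoint from $X$. Then the boundary of $U$ in $\widehat X$ is nonempty, and its polynomial hull contains $U$.
\end{lemma}

The second is a one-dimensional case of the Ohsawa--Takegoshi theorem. For a holomorphic $1$-form $\omega$ we write $|\omega|^2=i\omega\wedge\ol\omega$.

\begin{lemma}[\cite{OT}]\label{OT}
Let $R$ be an open Riemann surface, and let $\varphi$ be a continuous subharmonic function on $R$. Let $s$ be a bounded holomorphic function on $R$ all of whose zeros are simple, and let $r_0$ be a zero of $s$. Then there is a holomorphic $1$-form $\omega$ on $R$ that equals $ds$ at $r_0$, vanishes at every other zero of $s$, and satisfies $\int_Re^{-\varphi}|\omega|^2<\infty$.
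\end{lemma}

The third is needed only to bring the example for Theorem~\ref{exp} into $\C^3$.

\begin{lemma}[{\cite[Lemma~3.8]{Izzo}}]\label{generators}
Suppose a uniform algebra $A$ is generated by $f_1,f_2,\dots$, and that for each $n>N$ the function $f_n$ is a logarithm of a member of the closed unital algebra generated by $f_1,\dots,f_{n-1}$. Then $A$ has a set of $N+1$ generators.
\end{lemma}

The next two lemmas concern sparse sets.

\begin{lemma}\label{sum}
If $Y$ is $\gamma$-sparse and $Z$ is $\eta$-sparse, then $Y\oplus Z$ is $(\gamma+\eta)$-sparse.
\end{lemma}

\begin{proof}
Take the union of the exceptional sets. Condition (S1) is clear, and it implies compactness. For (S2) and (S3), apply the conditions for $Y$ and $Z$ with $T+1$ in place of $T$, and add the centers of the discs, respectively the functions, in pairs.
\end{proof}

\begin{lemma}\label{convex}
If $Y$ is $\gamma$-sparse with $\gamma<1$, then $Y$ is the polynomial hull of $Y|\partial\D$. In particular, $Y$ is polynomially convex.
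\end{lemma}

\begin{proof}
Let $S$ be the exceptional set, let $\Gamma=Y|\partial\D$, and let $E=\widehat\Gamma$. For a polynomial $Q$, the function $z\mapsto\max_{w\in Y_z}|Q(z,w)|$ is continuous on $\Dbar$ by (S1) and subharmonic on $\D\sm S$ by (S3). Since $S$ is finite, it is subharmonic on $\D$, and so it attains its maximum on $\partial\D$. Thus $Y\subset E$. Clearly $E\subset\Dbar\times\C$. We show that $E_{z_0}\subset Y_{z_0}$ for each $z_0\in\Dbar$.

First let $z_0\in\partial\D$ and $w_0\notin Y_{z_0}$. Choose a polynomial $q$ with $q(w_0)=1$ and $|q|<1$ on $Y_{z_0}$. For large $k$, the polynomial $q(w)\bigl((1+\ol z_0z)/2\bigr)^k$ has modulus less than $1$ on $\Gamma$ and equals $1$ at $(z_0,w_0)$. Hence $w_0\notin E_{z_0}$.

Next let $z_0\in\D\sm S$ and $w_0\in E_{z_0}$. Join $z_0$ to $\partial\D$ by a segment that misses $S$. Let $\Omega$ be the intersection of $\Dbar$ with a thin closed convex neighborhood of this segment, so that $\Omega\cap S=\emptyset$. The closure $J$ of $\partial\Omega\cap\D$ is a proper closed subset of the Jordan curve $\partial\Omega$. By Runge's theorem there is a polynomial $g(z)$ with $|g|\leq1$ on $J$ and $g(z_0)=2$. Let $H\geq2$ be the maximum of $|g|$ on $\Omega$, and let $M\geq1$ be a bound for the diameters of the fibers of $E$.

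Given $T\geq1$, take $h_1,\dots,h_N$ as in (S3), and put
\[
P(z,w)=\prod_{l=1}^N\bigl(w-h_l(z)\bigr),\qquad k=\lfloor T/\log H\rfloor .
\]
We have $|P|\leq M^N$ on $E|\Omega$. Over $\Omega\cap\partial\D$ the sets $E$ and $Y$ agree, so there $|P|\leq e^{-T}M^N$. It follows that $|Pg^k|\leq M^N$ on $E|\partial\Omega$. The function $Pg^k$ is a uniform limit of polynomials on $E|\Omega$, by Runge's theorem. Lemma~\ref{rossi}, applied to the part of $E$ over the interior of $\Omega$, now gives $|P(z_0,w_0)|\leq2^{-k}M^N$. Therefore
\[
\dist(w_0,Y_{z_0})\leq\min_l|w_0-h_l(z_0)|\leq2^{-k/N}M.
\]
Since $N\leq c_\Omega T^\gamma$ and $\gamma<1$, the right side tends to $0$ as $T\to\infty$. Thus $w_0\in Y_{z_0}$.

Finally let $z_0\in S$. We now know that $E\sm Y\subset S\times\C$. Hence $U=(E\sm Y)|\{z_0\}$ is open in $E$, and its boundary lies in the polynomially convex set $\{z_0\}\times Y_{z_0}$. By Lemma~\ref{rossi}, $U$ is empty.
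\end{proof}

The remaining lemmas are topological.

\begin{lemma}\label{stable}
Suppose $Y$ is inessential over $B$. Then there are a point $a\in B$ and a continuous function $\widetilde F$ on $\C^2$ that is zero-free on a neighborhood of $Y$ and equals $z-a$ whenever $z$ lies outside a certain compact subset of $B$. In particular, every compact subset of $\Dbar\times\C$ contained in that neighborhood is inessential over $B$.
\end{lemma}

\begin{proof}
Let $a$, $L$, and $F$ be as in the definition. Extend $F-(z-a)$ from $Y$ to a continuous function $\Phi$ on $\C^2$. Choose a continuous function $\chi$ with compact support in $B$ that equals $1$ on $L$. Then $\widetilde F=z-a+\chi(z)\Phi$ agrees with $F$ on $Y$.
\end{proof}

\begin{lemma}\label{dimension}
Let $Y\subset\Dbar\times\C$ be a compact set with totally disconnected fibers that is inessential over every open disc in $\D$. Then $\dim Y\leq1$.
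\end{lemma}

\begin{proof}
Fix $\vep>0$. Each fiber $Y_z$ is covered by finitely many disjoint open sets of diameter less than $\vep/2$, and by compactness the same sets cover all nearby fibers. A Lebesgue number argument gives $\delta>0$ with the following property: if $E\subset\C$ has diameter less than $\delta$, then $Y|E$ is a finite disjoint union of relatively open sets of diameter less than $\vep$.

Cover $\Dbar$ by finitely many closed squares from a grid of side $\delta/10$, each having an interior point in $\D$. Let $\Theta$ be the union of their boundaries. For each square $Q$, choose an open disc $B\subset Q\cap\D$, and take $a$ and $F$ as in the definition of inessentiality over $B$. For $y\in Y|Q$, let $\theta(y)$ be the point at which the ray from $a$ in the direction $F(y)$ meets $\partial Q$. Over $\partial Q$ we have $\theta(z,w)=z$. These maps therefore fit together to give a continuous map $\theta:Y\to\Theta$ with $|\theta(z,w)-z|<\delta/7$.

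The graph $\Theta$ has a finite cover by open sets $O$ of diameter less than $\delta/2$ in which no point belongs to three members. Each $\theta^{-1}(O)$ lies over a set of diameter less than $\delta$, and so splits into finitely many disjoint open subsets of $Y$ of diameter less than $\vep$. These subsets cover $Y$, and no point belongs to three of them.
\end{proof}

The next lemma moves a zero along an arc, on some of the sheets of $Y$ only.

\begin{lemma}\label{transport}
Let $Y\subset\Dbar\times\C$ be compact, let $B\subset\D$ be an open disc, and let $\alpha\subset B$ be a simple arc from $a$ to $b$. Let $V$ be a relatively open and closed subset of $Y|\alpha$. Then there is a continuous zero-free function $\tau$ on $Y|(\C\sm\{a,b\})$ such that, on its domain,
\begin{enumerate}
\item[(a)] $\tau=1$ whenever $z$ lies outside a certain compact subset of $B$,
\item[(b)] $\tau=(z-a)/(z-b)$ near $V$,
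\item[(c)] $\tau=1$ near $(Y|\alpha)\sm V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose disjoint open subsets $O$ and $O'$ of $Y$ containing $V$ and $(Y|\alpha)\sm V$, respectively. Choose an open set $U$ with $\alpha\subset U\subset B$ and $Y|U\subset O\cup O'$. Let $\chi$ be a continuous function with compact support in $U$ that equals $1$ near $\alpha$.

The function $(z-a)/(z-b)$ has a holomorphic logarithm $\lambda$ on $\C\sm\alpha$. Near $\alpha$ the function $e^{\chi\lambda}$ equals $(z-a)/(z-b)$, so it extends to a continuous zero-free function on $\C\sm\{a,b\}$. Let $\tau$ be this function of $z$ on $O\cap(Y|U)$, and let $\tau=1$ elsewhere.
\end{proof}

\begin{lemma}\label{paradox}
Let $Y\subset\Dbar\times\C$ be compact, and let $a,b_1,b_2,b_3$ be distinct points of an open disc $B\subset\D$. For $i=1,2,3$, let $\alpha_i^+$ and $\alpha_i^-$ be simple arcs in $B$ from $a$ to $b_i$, and let $V_i^\pm$ be a relatively open and closed subset of $Y|\alpha_i^\pm$. Suppose that
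\begin{enumerate}
\item[(a)] $V_i^+$ and $V_i^-$ have the same fiber over $b_i$, for each $i$,
\item[(b)] each point of $Y$ over $a$ lies in exactly one of the sets $V_i^+$ and in exactly two of the sets $V_i^-$.
\end{enumerate}
Then $Y$ is inessential over $B$.
\end{lemma}

\begin{proof}
Let $\tau_i^\pm$ be the function given by Lemma~\ref{transport} for $\alpha_i^\pm$ and $V_i^\pm$, and put
\[
F=(z-a)\prod_{i=1}^3\frac{\tau_i^+}{\tau_i^-}.
\]
This function is continuous and zero-free except over the four given points, and it equals $z-a$ when $z$ is outside a compact subset of $B$. Near a point of $Y$ over $b_i$ we have $\tau_i^+=\tau_i^-$, by (a). Near a point of $Y$ over $a$, condition (b) shows that $F$ is $(z-a)^{1+1-2}$ times a continuous zero-free function. Hence $F$ extends to a continuous zero-free function on $Y$.
\end{proof}

\section{Proof of Theorem~\ref{hull}}\label{hullproof}

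Steps 1 through 5 establish the following proposition. Steps 6 through 8 deduce the theorem from it.

\begin{proposition}\label{block}
Let $Y$ be $\gamma$-sparse, let $B\subset\D$ be an open disc, and let $\eta,\vep>0$. Then there is an $\eta$-sparse set $Z$, on which $|w|<\vep$, such that $Y\oplus Z$ is inessential over $B$.
\end{proposition}

After shrinking $B$, we may assume that $\ol B$ lies in $\D$ and misses the exceptional set of $Y$. Put $C=2^{1/\eta}$.

\step{1}{We construct a branched covering with nonamenable monodromy, and a subharmonic function on it that tends rapidly to $-\infty$.}

Let $G$ be the group with generators $s_1,s_2,s_3$ and relations $s_i^2=e$. Each $g\in G$ is represented by a unique reduced word, that is, a word in which no two adjacent letters are equal. Its length is denoted by $|g|$. There are $3\cdot2^{n-1}$ reduced words of each length $n\geq1$. Let $K$ be the Cantor set of infinite reduced words, on which $G$ acts by left multiplication. Let $U_i\subset K$ consist of the words that begin with $s_i$. Then
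\begin{equation}\label{pieces}
K=U_1\sqcup U_2\sqcup U_3,\qquad s_iU_i=K\sm U_i .
\end{equation}

Choose distinct points $a,b_1,b_2,b_3$ of $B$ on the horizontal line through its center, and choose disjoint closed discs $\Delta_i\subset B$ centered at the points $b_i$. Put
\[
v(z)=\sum_{i=1}^3\log|z-b_i|.
\]
Choose $M>0$ so that $v\leq M$ for $|z|<3$ and $v\geq-M$ on each circle $\partial\Delta_i$. Put $A=2M+2C$. Then choose $\rho>0$ so small that each disc $\{|z-b_i|\leq2\rho\}$ lies in the interior of $\Delta_i$ and misses $a$, and that
\begin{equation}\label{neck}
v+M-A\leq-AC\quad\text{on these three discs.}
\end{equation}

Let $I_i$ be the segment $[b_i-\rho,b_i+\rho]$. For each $g\in G$ take a copy $R_g$ of $\{|z|<3\}\sm(I_1\cup I_2\cup I_3)$. For all $g$ and $i$, join the upper edge of $I_i$ in $R_g$ to the lower edge of $I_i$ in $R_{gs_i}$. With the endpoints of the slits included as simple branch points, the result is an open Riemann surface $R$. The projection $z:R\to\{|z|<3\}$ is a covering map except over the set
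\[
S=\{b_i\pm\rho:i=1,2,3\}.
\]
The group $G$ acts on $R$ by automorphisms that preserve $z$, with $g$ carrying $R_k$ to $R_{gk}$. The action is transitive on every fiber of $z$, and free on the fibers over points not in $S$. We write $\ol R_g$ for the closure of $R_g$ in $R$.

For $n\geq0$ put
\[
\psi_n=C^n(v+M-A),\qquad \ell_n=-AC^n .
\]
On the sheet $R_g$, with $n=|g|$, define
\[
\varphi=
\begin{cases}
\max(\psi_n,\ell_m)&\text{over }\Delta_i,\text{ where }m=\max(|g|,|gs_i|),\\
\psi_n&\text{elsewhere.}
\end{cases}
\]
Here $m$ is $n$ or $n+1$. On $\partial\Delta_i$ we have $\psi_n\geq\ell_n\geq\ell_m$, so $\varphi$ is continuous and subharmonic on $R_g$. Near $I_i$, inequality \eqref{neck} gives $\psi_n\leq\ell_{n+1}\leq\ell_m$. Thus $\varphi$ equals the same constant $\ell_m$ near $I_i$ on both $R_g$ and $R_{gs_i}$. Consequently $\varphi$ extends to a continuous subharmonic function on $R$. Since $\psi_n$ and $\ell_n$ are at most $(2M-A)C^n$,
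\begin{equation}\label{weight}
\varphi\leq-2C^{|g|+1}\quad\text{on }\ol R_g .
\end{equation}

\step{2}{We construct holomorphic functions on $R$ that decrease doubly exponentially.}

Let $L=\ol R_e\cap\{|z|\leq2\}$, a compact set. Call a holomorphic function $f$ on $R$ \emph{rapid} if there is a constant $c$ such that
\[
|f|\leq c\exp\bigl(-C^{|g|}\bigr)\quad\text{on }gL,\text{ for every }g\in G.
\]
We claim that if $r_0\in R$ and $z_0=z(r_0)\notin S$, then some rapid function equals $1$ at $r_0$ and vanishes at every other point over $z_0$.

Apply Lemma~\ref{OT} with $s=z-z_0$ to obtain a form $\omega$. Let $p(z)=\prod_{b\in S}(z-b)$, and put
\[
f=\frac{p(z)}{p(z_0)}\,\frac{\omega}{dz}.
\]
The form $dz$ vanishes only at the branch points, and there to first order, while $p(z)$ vanishes there to second order. So $f$ is holomorphic on $R$, and it has the required values over $z_0$.

Choose an open neighborhood $O$ of $L$ contained in $\ol R_e\cup\ol R_{s_1}\cup\ol R_{s_2}\cup\ol R_{s_3}$. By the mean value inequality in finitely many charts, there is a constant $c$ such that
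\[
\max_L\Bigl|p(z)\frac{\omega'}{dz}\Bigr|^2\leq c\int_O|\omega'|^2
\]
for every holomorphic $1$-form $\omega'$ on $R$. Apply this to $\omega'=g^*\omega$. By \eqref{weight} we have $\varphi\leq-2C^{|g|}$ on $gO$. Hence
\[
|p(z_0)|^2\max_{gL}|f|^2\leq c\int_{gO}|\omega|^2\leq c\exp\bigl(-2C^{|g|}\bigr)\int_Re^{-\varphi}|\omega|^2,
\]
and $f$ is rapid.

\step{3}{We form Poincar\'e series and show that they define sparse sets.}

Let $\chi_i$ be the characteristic function of $U_i$. For a rapid function $f$ and an index $i$, put
\begin{equation}\label{series}
W(r,\xi)=\sum_{g\in G}f(gr)\,\chi_i(g\xi)\qquad(r\in R,\ |z(r)|<2,\ \xi\in K).
\end{equation}
If $r\in kL$, then $|f(gr)|\leq c\exp(-C^{|g|-|k|})$. A compact subset $E$ of $R\cap\{|z|<2\}$ is covered by finitely many of the sets $kL$. There are therefore constants $c_1,c_2>0$, depending on $E$ and $f$, such that
\[
\sum_{|g|\geq n}|f(gr)|\leq c_1\exp(-c_2C^n)\qquad(r\in E,\ n\geq0).
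\]
Thus $W$ is continuous, and it is holomorphic in $r$. Rearranging the series gives
\begin{equation}\label{invariance}
W(gr,g\xi)=W(r,\xi)\qquad(g\in G).
\end{equation}
Suppose $\xi$ and $\xi'$ have the same first $n$ letters. If $|g|<n$, then $g\xi$ and $g\xi'$ have the same first letter. Hence
\begin{equation}\label{modulus}
|W(r,\xi)-W(r,\xi')|\leq c_1\exp(-c_2C^n)\qquad(r\in E).
\end{equation}
Given $T\geq1$, the least $n\geq1$ for which the right side is at most $e^{-T}$ satisfies $C^n=O(T)$, and therefore $2^n=O(T^\eta)$. So:
\begin{equation}\label{net}
\parbox{0.82\textwidth}{$K$ can be divided into $O(T^\eta)$ sets on each of which $W(r,\cdot)$ varies by at most $e^{-T}$, for every $r\in E$.}
\end{equation}

Properties \eqref{invariance}, \eqref{modulus}, and \eqref{net} hold equally, with other constants, for any finite linear combination $W$ of series of the form \eqref{series}. For such a $W$, define $Z(W)\subset\Dbar\times\C$ by
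\[
Z(W)_z=\{W(r,\xi):\xi\in K\},\qquad\text{where }z(r)=z .
\]
By \eqref{invariance}, the choice of $r$ does not matter.

The set $Z(W)$ is $\eta$-sparse with exceptional set $S$. Indeed, (S1) holds because $W$ is continuous, $K$ is compact, and $z:R\to\C$ is open. Condition (S2) follows from \eqref{net} with $E=\ol R_e\cap\{|z|\leq1\}$. For (S3), choose a holomorphic section $\sigma$ of the covering on a convex neighborhood of $\Omega$, let $\HH$ consist of the functions $W(\sigma(\cdot),\xi)$ with $\xi\in K$, and use \eqref{net} with $E=\sigma(\Omega)$.

\step{4}{We choose $W$ so that certain sheets of $Y\oplus Z(W)$ stay apart over six arcs.}

Let $\alpha_i^+$ and $\alpha_i^-$ be the upper and lower semicircles from $a$ to $b_i$. They lie in $B$ and meet the slits only at $b_i$. Let $\beta_i^\pm$ be the lift of $\alpha_i^\pm$ that starts at the point $r_a$ of $R_e$ over $a$. It ends at a point $r_i^\pm$ on the upper, respectively lower, edge of $I_i$ in $R_e$. By the way the sheets were joined,
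\begin{equation}\label{ends}
r_i^+=s_ir_i^- .
\end{equation}
Call $(r,\xi,\xi')$ a \emph{test triple} if, for some $i$, we have $r\in\beta_i^+\cup\beta_i^-$, $\xi\in U_i$, and $\xi'\notin U_i$. We shall find $W$, as small as we please, such that
\begin{equation}\label{apart}
y+W(r,\xi)\neq y'+W(r,\xi')
\end{equation}
for every test triple and all $y,y'\in Y_{z(r)}$.

Let $r_0\in\beta_i^+\cup\beta_i^-$. If $f$ is the rapid function found in Step~2 for $r_0$, the series \eqref{series} satisfies $W(r_0,\xi)=\chi_i(\xi)$. By continuity and compactness, there are therefore finitely many series $W_1,\dots,W_m$ such that the vector
\[
d(r,\xi,\xi')=\bigl(W_l(r,\xi)-W_l(r,\xi')\bigr)_{l=1}^m\in\C^m
\]
has norm at least $1/2$ for every test triple. Let $\Lambda\subset\C\times\C^m$ be the set of all pairs $\bigl(y-y',\,d(r,\xi,\xi')\bigr)$, where $(r,\xi,\xi')$ is a test triple and $y,y'\in Y_{z(r)}$.

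We estimate the size of $\Lambda$. Let $\HH$ be the family given by (S3) for $Y$ and $\Omega=\ol B$. By Cauchy's estimates, the members of $\HH$ are uniformly Lipschitz on the arcs $\alpha_i^\pm$, and the functions $W_l(\cdot,\xi)$ are uniformly Lipschitz on the arcs $\beta_i^\pm$. Divide each arc into $O(e^T)$ pieces of length at most $e^{-T}$. Use (S3) for $y$ and $y'$, and use \eqref{modulus} as in \eqref{net} for $\xi$ and $\xi'$. We find that $\Lambda$ is covered by $O(e^TT^{2\gamma+2\eta})$ balls of radius $O(e^{-T})$, whose centers may be taken in $\Lambda$.

Call a point $t$ of the unit ball of $\C^m$ \emph{bad} if $u+\sum_lt_ld_l=0$ for some $(u,d)\in\Lambda$. If $t$ is bad, then
\[
\Bigl|u^0+\sum_lt_ld_l^0\Bigr|=O(e^{-T})
\]
for one of the centers $(u^0,d^0)$. Since $|d^0|\geq1/2$, each center accounts for a set of $t$ of measure $O(e^{-2T})$. The bad points thus have outer measure $O(e^{-T}T^{2\gamma+2\eta})$ for every $T$, and so form a null set.

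Choose $t$ not bad, and put $W=\sum_lt_lW_l$ and $Z=Z(W)$. Then \eqref{apart} holds. By taking $t$ small we also ensure that $|w|<\vep$ on $Z$.

\step{5}{We prove that $Y\oplus Z$ is inessential over $B$.}

For a compact set $U\subset K$, let
\[
V_i^\pm(U)=\bigl\{\bigl(z(r),\,y+W(r,\xi)\bigr):r\in\beta_i^\pm,\ y\in Y_{z(r)},\ \xi\in U\bigr\}.
\]
The compact sets $V_i^\pm(U_i)$ and $V_i^\pm(K\sm U_i)$ have union $(Y\oplus Z)|\alpha_i^\pm$, and they are disjoint by \eqref{apart}. Hence each is relatively open and closed. We apply Lemma~\ref{paradox} to the sets
\[
V_i^+=V_i^+(U_i),\qquad V_i^-=V_i^-(K\sm U_i).
\]

By \eqref{invariance} and \eqref{ends}, we have $W(r_i^+,\xi)=W(r_i^-,s_i\xi)$. Since $s_iU_i=K\sm U_i$, the sets $V_i^+$ and $V_i^-$ have the same fiber over $b_i$. This is hypothesis (a).

By \eqref{pieces} and \eqref{apart}, the three sets $\{y+W(r_a,\xi):y\in Y_a,\ \xi\in U_i\}$ partition the fiber of $Y\oplus Z$ over $a$. The $i$th of them is the fiber of $V_i^+$, and its complement is the fiber of $V_i^-$. This gives hypothesis (b), and Proposition~\ref{block} is proved.

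\step{6}{We construct $X$ and identify its hull.}

Enumerate as $B_1,B_2,\dots$ the open discs in $\D$ with rational center and radius. Let $Y^0=\Dbar\times\{0\}$, which is $0$-sparse, and let $\delta_0=1$. We choose sets $Y^n=Y^{n-1}\oplus Z^n$ and numbers $\delta_n>0$ by induction.

By Proposition~\ref{block}, choose a $2^{-n-1}$-sparse set $Z^n$, on which
\[
|w|<2^{-n}\min(\delta_0,\dots,\delta_{n-1}),
\]
such that $Y^n$ is inessential over $B_n$. By Lemma~\ref{sum}, $Y^n$ is $\frac12$-sparse. By Lemma~\ref{convex}, it is the polynomial hull of $Y^n|\partial\D$. Now choose $\delta_n$ so small that the compact set
\[
E^n=\{(z,w)\in\Dbar\times\C:\dist(w,Y^n_z)\leq\delta_n\}
\]
has the following properties.
\begin{enumerate}
\item[(1)] It is inessential over $B_n$.
\item[(2)] Its polynomial hull lies within distance $1/n$ of $Y^n$.
\item[(3)] Each of its fibers is covered by finitely many discs whose radii sum to less than $1/n$.
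\end{enumerate}
These can be arranged by Lemma~\ref{stable}, by the polynomial convexity of $Y^n$, and by (S2), respectively.

The fibers $Y^n_z$ converge in the Hausdorff metric, uniformly in $z$. Their limits are the fibers of a compact set $Y\subset\Dbar\times\C$. These fibers are nonempty and depend continuously on $z$, and $Y\subset E^n$ for every $n\geq1$. Put $X=Y|\partial\D$.

Every polynomial has the same maximum modulus on $Y^n$ as on $Y^n|\partial\D$. Letting $n\to\infty$ gives $Y\subset\widehat X$. By (2), $\widehat X$ lies within distance $1/n$ of $Y^n$ for every $n$, so $\widehat X\subset Y$. Thus $\widehat X=Y$. By (3), the fibers of $Y$ have length zero and are therefore totally disconnected. This proves assertion (i) of the theorem.

\step{7}{We prove that $\widehat X$ and $\widehat X\sm X$ have dimension one.}

Every open disc in $\D$ contains some $B_n$. By (1), $Y$ is therefore inessential over every such disc, and Lemma~\ref{dimension} gives $\dim Y\leq1$.

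If the nonempty locally compact space $Y\sm X$ were zero-dimensional, it would contain a nonempty compact open set. That set would have empty boundary in $Y$, contrary to Lemma~\ref{rossi}. Hence $1\leq\dim(Y\sm X)\leq\dim Y\leq1$, which is assertion (ii).

\step{8}{We prove that $(\D\times\C)\sm\widehat X$ is a domain of holomorphy.}

The function $u_n(z,w)=-\log\dist(w,Y^n_z)$ is continuous on $(\D\times\C)\sm Y^n$. Away from finitely many vertical lines, (S3) shows that it is locally a supremum of the pluriharmonic functions $-\log|w-h(z)|$. It is therefore plurisubharmonic off these lines and, being continuous, across them as well.

On $(\D\times\C)\sm Y$ the functions $u_n$ converge locally uniformly to $u(z,w)=-\log\dist(w,Y_z)$. Hence
\[
\max\bigl(u,\ |w|^2,\ -\log(1-|z|^2)\bigr)
\]
is a continuous plurisubharmonic exhaustion function for $(\D\times\C)\sm Y$. This open set is connected, because $Y$ is bounded and each $\C\sm Y_z$ is connected. By Oka's solution of the Levi problem, it is a domain of holomorphy. The proof of Theorem~\ref{hull} is complete.

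\section{Proof of Theorem~\ref{exp}}\label{expproof}

\step{1}{We adjoin a sequence of truncated logarithms.}

We use coordinates $z_1,z_2,\zeta_1,\zeta_2,\dots$ and write $\|z\|^2=|z_1|^2+|z_2|^2$. Choose a sequence $(q_n)$ of polynomials in which every polynomial with Gaussian rational coefficients occurs infinitely often, and in which $q_n$ involves only $z_1,z_2,\zeta_1,\dots,\zeta_{n-1}$.

We construct closed complex submanifolds $\Sigma_n\subset\C^{n+2}$ of pure dimension two, compact sets $Q_n\subset\Sigma_n$, and points $x_n\in Q_n$. Let $\Sigma_0=\C^2$, let $Q_0$ be the closed unit ball, and let $x_0=0$.

Given these objects for $n-1$, choose a constant $\alpha_n$ with $|\alpha_n|<1/n$ such that $p_n=q_n+\alpha_n$ does not vanish at $x_{n-1}$. Put
\[
\Sigma_n=\{(y,\zeta_n)\in\Sigma_{n-1}\times\C:e^{\zeta_n}=p_n(y)\}.
\]
This set is closed and is locally a graph over $\Sigma_{n-1}$. Let $c_n$ be a logarithm of $p_n(x_{n-1})$, and let $x_n=(x_{n-1},c_n)$. Choose a real number $M_n$ with $|p_n|\leq e^{M_n}$ on $Q_{n-1}$. For $\eta_n>0$ put
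\[
u_n=\eta_n(M_n-\zeta_n),\qquad h_n=\operatorname{Re}\frac{u_n}{1+u_n}.
\]
Take $\eta_n$ so small that $|u_n|<1$ and $h_n<2^{-n-1}$ at $x_n$. Finally put
\[
Q_n=\{y\in\Sigma_n:\|z\|\leq1\text{ and }|u_j|\leq1\text{ for }j=1,\dots,n\},
\]
and let $\Gamma_n=Q_n\cap\{\|z\|=1\}$.

On $Q_n$ we have $\operatorname{Re}u_j\geq0$ for $j\leq n$. The identity
\[
h_j=\frac{\operatorname{Re}u_j+|u_j|^2}{|1+u_j|^2}
\]
shows that $h_j\geq0$ on $Q_n$, and that $h_j=1/2$ wherever $|u_j|=1$ on $Q_n$.

\step{2}{We prove that every polynomial on $\C^{n+2}$ that vanishes at $x_n$ has a zero on $\Gamma_n$.}

Let $V$ be the zero set of such a polynomial in $\Sigma_n$. It is an analytic set of positive dimension at each of its points. The function $h=h_1+\dots+h_n$ is pluriharmonic near $Q_n$, and $h(x_n)<1/2$. Among the points at which $h$ attains its minimum over $V\cap Q_n$, choose a point $y$ of greatest Euclidean norm. Since $h(y)<1/2$, we have $|u_j(y)|<1$ for every $j\leq n$.

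Suppose $y\notin\Gamma_n$. Then $Q_n$ contains a neighborhood of $y$ in $V$. By the minimum principle, $h$ is constant on a neighborhood of $y$ in $V$. The Euclidean norm then has a local maximum on $V$ at $y$, which is impossible on an analytic set of positive dimension. Hence $y\in\Gamma_n$.

\step{3}{We pass to the limit.}

Let $\Pi$ be the product of the closed unit ball of $\C^2$ with the discs $\{\zeta_n:|u_n|\leq1\}$, $n\geq1$. Let $\Gamma_n^*$ be the set of points of $\Pi$ whose first $n+2$ coordinates form a point of $\Gamma_n$. These compact sets decrease. Put
\[
\Gamma=\bigcap_n\Gamma_n^*,\qquad x=(0,0,c_1,c_2,\dots).
\]

Let $p$ be a polynomial. By Step~2, $p-p(x)$ has a zero on $\Gamma_n^*$ for all large $n$, and hence, by compactness, a zero on $\Gamma$. In particular, $\Gamma$ is nonempty and $|p(x)|\leq\max_\Gamma|p|$. Evaluation at $x$ therefore extends to a multiplicative linear functional on $P(\Gamma)$. It annihilates $z_1$ and $z_2$, so it is not evaluation at a point of $\Gamma$.

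The polynomials $p_n$ are dense in $P(\Gamma)$, and $p_n=e^{\zeta_n}$ on $\Gamma$. Thus the exponentials are dense in $P(\Gamma)$.

By Lemma~\ref{generators} with $N=2$, the algebra $P(\Gamma)$ has three generators. Let $X\subset\C^3$ be the image of $\Gamma$ under them. Then $P(X)$ is isomorphic to $P(\Gamma)$, and the functional just found corresponds to a point of $\widehat X\sm X$. This proves Theorem~\ref{exp}.

\section{A nonapproximation result}\label{last}

Every neighborhood of Wermer's hull \cite{Wermer} contains an analytic curve that is a branched covering of $\D$. The following proposition shows that such a hull has dimension at least two. It also shows that the hull in Theorem~\ref{hull} is not a limit of curves over any disc, however small.

\begin{proposition}
Let $Y\subset\Dbar\times\C$ be a compact set of dimension at most one, and let $B\subset\D$ be an open disc. Then some neighborhood of $Y$ contains no nonempty closed analytic subset of $B\times\C$ of pure dimension one.
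\end{proposition}

\begin{proof}
Let $a$ be the center of $B$, and let $r>0$ be less than its radius. Since $\dim Y\leq1$, the function $(z-a)/|z-a|$ extends from $Y\cap\{|z-a|\geq r\}$ to a continuous map of $Y$ into the unit circle \cite[Theorem~VI~4]{HW}. Multiplying the extension by $\max(|z-a|,r)$ shows that $Y$ is inessential over $B$. Let $\widetilde F$ be the function given by Lemma~\ref{stable}, and let $O$ be a bounded neighborhood of $Y$ on which $\widetilde F$ has no zeros.

Suppose $O$ contains an analytic set $V$ as in the statement. Since $V$ is bounded, its normalization is a branched covering of $B$ of some finite degree $d\geq1$. Choose a closed disc $B'\subset B$ centered at $a$ such that $\partial B'$ contains no critical value and $\widetilde F=z-a$ over $\partial B'$. The part of the normalization over $B'$ is a compact bordered surface on which $\widetilde F$ has no zeros. The total winding number of $\widetilde F$ along its border is therefore $0$. But that winding number is also the winding number of $z-a$, which is $d$. This is a contradiction.
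\end{proof}

\end{document}
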